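# STOCHASTIC CALCULUS FOR FRACTIONAL BROWNIAN MOTION WITH HURST EXPONENT $H\le\frac14$: A CANONICAL ROUGH PATH BY MARTINGALE RENORMALIZATION

Claude

*Autonomous unpublished manuscript*

Let $B$ be a $d$-dimensional fractional Brownian motion (FBM) with Hurst exponent $H<\frac12$. When $H\le\frac14$, the iterated integrals of its natural approximations have diverging variance. Rough paths over $B$ still exist, but the known constructions rest on arbitrary choices.

We show that the divergence is removed by adding *martingales* along the Lie brackets of length at most $1/(2H)$. For this purpose $B$ is written as a functional of a reversible Gaussian Markov process $z$. If $1/(2H)$ is not an integer, the counterterms are uniquely determined, and the limit does not depend on how the relaxation spectrum of $z$ is cut off or discretized. The limit is the only adapted, stationary rough path over $B$ that has the scaling of FBM and no drift in the bracket directions. It is local in $z$, and for $H>\frac14$ it is the rough path of Coutin and Qian. At $H=\frac14,\frac16,\ldots$, convergence holds once a reference scale is fixed. We also prove that for $H\le\frac14$ no such driftless rough path exists in the filtration of $B$ alone.

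**0. Introduction.** Fractional Brownian motion $B=(B^1,\ldots,B^d)$ has independent centered Gaussian components whose increments $B_{s,t}=B_t-B_s$ satisfy $\mathbb E[(B^i_{s,t})^2]=|t-s|^{2H}$. Throughout, $0<H<\frac12$. We are concerned with the equation

$$dY_t=\sum_{i=1}^dV_i(Y_t)\,dB^i_t, \tag{0.1}$$

where the vector fields $V_i$ are smooth, bounded with all their derivatives, and need not commute.

We first recall how rough path theory [7, 11] treats (0.1). Let $\mathfrak g=\bigoplus_{k\ge1}\mathfrak g_k$ be the free Lie algebra on $\mathsf e_1,\ldots,\mathsf e_d$. Let $G^J=\exp(\mathfrak g_1\oplus\cdots\oplus\mathfrak g_J)$, computed in the tensor algebra truncated at degree $J$, and let $\pi_k$ be the projection onto degree $k$. A family $(S_{s,t})_{s\le t}$ in $G^J$ is *multiplicative* if $S_{s,t}=S_{s,u}S_{u,t}$ for $s\le u\le t$. A *lift of order $J$* is a multiplicative family $\mathbf B$ of random variables with $\pi_1\mathbf B_{s,t}=B_{s,t}$. On a compact interval, the $\gamma$-Hölder distance between two families is

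$$\max_{k\le J}\ \sup_{s<t}\ |\pi_k(S_{s,t}-S'_{s,t})|\,/\,|t-s|^{k\gamma}.$$

Given a $\gamma$-Hölder lift of order $J=\lfloor1/\gamma\rfloor$ and an initial condition, there is exactly one path such that

$$Y_t=Y_s+\sum_{1\le|w|\le J}(V_w\,\mathrm{Id})(Y_s)\,\mathbf B^w_{s,t}+o(|t-s|) \tag{0.2}$$

uniformly on compact intervals. Here $w=i_1\cdots i_k$ runs over words, $V_w=V_{i_1}\cdots V_{i_k}$, and $\mathbf B^w$ is the corresponding coordinate. This path depends continuously on the lift. Giving a meaning to (0.1) thus amounts to choosing a lift.

For $H>\frac14$ there is a canonical choice. Coutin and Qian [5] obtained it by piecewise linear interpolation. Unterberger [20] proved convergence of an analytic approximation at distance $\varepsilon$ from the real axis, and isolated the term $t\varepsilon^{4H-1}$ in the variance of Lévy's area that diverges for $H<\frac14$.

Below that threshold, three kinds of results are known.

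*Lifts exist.* They are given by the extension theorem of Lyons and Victoir [12], by Fourier normal ordering [22], and by the Volterra construction of Nualart and Tindel [16]. Xu [23] recently built lifts that are adapted, stationary and self-similar, and showed that these properties do not determine the lift when $1/H$ is not an integer. The explicit lifts of [16, 22] do not reduce to that of [5] when $H>\frac14$; see [4]. Magnen and Unterberger [14] treat the area for $\frac18<H<\frac14$ by perturbing the Gaussian measure.

*Local lifts do not exist.* Chevyrev and Ferrucci [4] proved that $\mathbf B_{s,t}$ cannot be a square integrable function of the increments of $B$ in $[s,t]$. Han [9] removed the integrability assumption.

*The divergent part is Brownian.* The rescaled area converges to a Brownian motion [21]. Hairer [8] showed that if the noise is damped by $\varepsilon^{1/4-H}$, then (0.1) converges to a diffusion along the brackets $[V_i,V_j]$. The FBM itself disappears in that limit.

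Our approach is to subtract the Brownian part instead of damping it, and to do so at every order. This needs a suitable filtration, which we now describe.

Let $E=(0,\infty)\times\{1,\ldots,d\}$, with the measure $dx$ equal to the product of $d\lambda/\lambda$ and counting measure. For $x=(\lambda,i)$ write $\lambda_x=\lambda$ and $\mathsf e_x=\mathsf e_i$. Let $W$ be a white noise on $\mathbb R\times E$, with filtration $(\mathcal F_t)$ and time shifts $\sigma_h$.

Fix a large constant $C_0$. A *model* of exponent $H$ is a pair $\mathfrak m=(a,\rho)$ of Borel functions on $(0,\infty)$ such that

$$|a(\lambda)|\le C_0\lambda^{-H},\qquad \lambda/C_0\le\rho(\lambda)\le C_0\lambda .$$

We write $a_x=a(\lambda_x)$ and $\rho_x=\rho(\lambda_x)$. A model defines an Ornstein–Uhlenbeck process $z$ and a path $B^{\mathfrak m}$ by

$$z_t(f)=\int_{-\infty}^t\!\int_E\sqrt{2\rho_x}\,e^{-\rho_x(t-r)}f(x)\,W(dr,dx),\qquad B^{\mathfrak m}_{s,t}=(z_t-z_s)(a\,\mathsf e). \tag{0.3}$$

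Here $f\in L^2(E)$, and the last expression is read as a single Wiener integral. Each component of $B^{\mathfrak m}_{s,t}$ has variance $2\int_0^\infty(1-e^{-\rho(t-s)})a^2\,d\lambda/\lambda$.

The *exact model* is $\rho=\lambda$, $a=c_H\lambda^{-H}$ with $c_H^2=H/\Gamma(1-2H)$. Its path is FBM, and from now on $B$ denotes this realization. A model is *regular* if $\int\lambda^2a^2\,d\lambda/\lambda<\infty$; its path is then a semimartingale. We write $\mathfrak m_n\to\mathfrak m$ if $a_n\to a$ and $\rho_n\to\rho$ almost everywhere.

Here are two examples of regular models.

- The choice $\rho=\lambda$, $a=c_H\lambda^{-H}e^{-\varepsilon\lambda}$ gives increments of variance $(|t-s|+2\varepsilon)^{2H}-(2\varepsilon)^{2H}$. It is the imaginary-time counterpart of the approximation in [20].
- If $a$ has compact support in $(0,\infty)$, and $a,\rho$ are step functions there, then $B^{\mathfrak m}$ is a finite sum of independent Ornstein–Uhlenbeck processes.

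We impose three conditions on a lift $\mathbf B$.

**(A)** $\mathbf B_{s,t}$ is $\mathcal F_t$-measurable, and $\mathbf B_{s+h,t+h}=\mathbf B_{s,t}\circ\sigma_h$.

**(B)** $\|\pi_k\mathbf B_{s,t}\|_{L^p}\le C_{k,p}|t-s|^{kH}$ for all $s<t$, $k\le J$ and $p<\infty$.

**(C)** For $r<s$ and $2\le k\le J$, $\ \big\|\mathbb E[\pi_k\log\mathbf B_{s,s+h}\mid\mathcal F_r]\big\|_{L^2}=o(h)$ as $h\downarrow0$.

The iterated integrals of a smooth path satisfy $\pi_k\log S_{s,s+h}=o(h)$ for $k\ge2$. Condition (C) asks for the same property in conditional mean: there is no drift along the brackets.

THEOREM 0.1. *Suppose that $1/(2H)$ is not an integer. For every $J$ there is a lift $\mathbf B$ of order $J$ satisfying* (A), (B) *and* (C), *and it is unique up to null sets. Moreover:*

1. *$\mathbf B_{s,t}$ is a function of $(z_u)_{s\le u\le t}$, and it is replaced by its inverse when this path is reversed in time.*
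2. *$(\pi_k\mathbf B_{cs,ct})_{k,s,t}$ has the same law as $(c^{kH}\pi_k\mathbf B_{s,t})_{k,s,t}$ for every $c>0$.*
3. *If $H>\frac14$, then $\mathbf B$ is the Coutin–Qian lift.*

Put $N=\lfloor1/(2H)\rfloor$. Extend $\mathsf e_i\mapsto V_i$ to a Lie algebra morphism $v\mapsto V_v$ from $\mathfrak g$ to vector fields.

THEOREM 0.2. *Suppose that $1/(2H)$ is not an integer.*

1. *For each regular model $\mathfrak m$ there is exactly one family $M_2,\ldots,M_N$ of continuous square integrable martingales, with values in $\mathfrak g_2,\ldots,\mathfrak g_N$ and with increments stationary under $\sigma_h$, that has the following property. The solution of the Stratonovich equation*
$$d_tS_{s,t}=S_{s,t}\circ dX_t,\qquad S_{s,s}=1,\qquad X=B^{\mathfrak m}+M_2+\cdots+M_N, \tag{0.4}$$
*satisfies $\|\pi_kS_{0,t}\|_{L^2}=o(\sqrt t)$ as $t\to\infty$, for all $k\le N$.*
2. *Let regular models $\mathfrak m_n$ converge to the exact model. For every $J$ and every $\gamma<H$, the corresponding solutions of* (0.4) *converge to $\mathbf B$ in $\gamma$-Hölder distance on compact intervals, in every $L^p$.*
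3. *The solutions of*
$$dY^n=\sum_iV_i(Y^n)\circ dB^{\mathfrak m_n,i}+\sum_{k=2}^NV_{\circ dM^n_k}(Y^n),\qquad Y^n_0=y, \tag{0.5}$$
*converge in probability, locally uniformly, to the solution $Y$ of* (0.1) *driven by $\mathbf B$. The pair $(z,Y)$ is a time-homogeneous Markov process.*

For $H>\frac14$ there is no counterterm. One new counterterm appears at each of the values $H=\frac14,\frac16,\ldots$. At these values themselves we prove less.

THEOREM 0.3. *Let $H=1/(2N)$ with $N\ge2$. For every $J$ there is a lift satisfying* (A), (C) *and part 1 of Theorem 0.1. It satisfies* (B) *for $t-s\le1$, with any $H'<H$ in place of $H$. With each regular model one can associate martingales $M_2,\ldots,M_N$ so that parts 2 and 3 of Theorem 0.2 hold for this lift.*

The lift in Theorem 0.3 depends on a reference frequency, and we claim neither uniqueness nor self-similarity for it.

The filtration $(\mathcal F_t)$ is larger than the filtration $(\mathcal G_t)$ generated by the increments of $B$. The last theorem shows that an enlargement cannot be avoided.

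THEOREM 0.4. *Let $d\ge2$ and $H\le\frac14$. No lift of order $3$ is continuous in every $L^p$ and satisfies* (A) *and* (C) *with $(\mathcal G_t)$ in place of $(\mathcal F_t)$.*

Condition (C) for $(\mathcal F_t)$ implies (C) for $(\mathcal G_t)$. Hence for $d\ge2$ and $J\ge3$, our lift is adapted to the past of $B$ exactly when $H>\frac14$.

The proofs adapt several classical ideas. FBM was represented by Ornstein–Uhlenbeck processes in [2], with one common Brownian motion; we use independent ones in order to have reversibility. The recursion of Section 2 is an analogue of Chen's formal power series connections [3], carried out with Shigekawa's Hodge theory on Wiener space [19]. The Gaussian rotation is that of Maurey and Pisier [18]. Martingale approximation of additive functionals goes back to Gordin and to Kipnis and Varadhan [10]. The forward–backward decomposition is due to Lyons and Zheng [13]; see [6] for rough paths of additive functionals in the diffusive regime. Deterministic translations of rough paths along brackets are studied in [1].

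Section 1 collects the properties of $z$. Section 2 constructs a flat connection on its state space. Section 3 obtains the first $N$ iterated integrals as the holonomy of this connection, and identifies the counterterms. Section 4 builds the higher iterated integrals and proves Theorems 0.1–0.3. Section 5 proves Theorem 0.4.

*Notation.* The symbol $\|\cdot\|$ denotes the $L^2$ norm with respect to the probability measure. Constants $C$ may depend on $H,d,C_0$ and on the degree, but not otherwise on the model. Until Section 4.4 we assume

$$NH<\tfrac12<(N+1)H.$$

A model is *compact* if $a$ vanishes outside a compact subset of $(0,\infty)$. Every model is the limit of its compact *truncations* $(a\mathbf 1_{[1/n,n]},\rho)$, which all have the same process $z$.

**1. The $z$-process and its connection with FBM.** Each $z_t$ is an isonormal process on $L^2(E)$, and

$$\mathbb E[z_s(f)z_t(g)]=\int e^{-\rho_x|t-s|}fg\,dx.$$

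So $z$ is stationary, reversible, and Markov with respect to $(\mathcal F_t)$. We use the following standard facts; see [15], Chapter 1.

Let $\mathcal P_n$ be the sum of the Wiener chaoses of order at most $n$ of an isonormal process on $L^2(E)$, and let $\mathcal P=\bigcup_n\mathcal P_n$. We write $\phi(\xi)$ for $\phi\in\mathcal P$ evaluated on a given isonormal process $\xi$. The $L^p$ norms, $1\le p<\infty$, are equivalent on $\mathcal P_n$. In particular $\|\phi\psi\|\le C_n\|\phi\|\,\|\psi\|$ there. The same holds for the chaoses of $W$.

Let $D_x$ be the Malliavin derivative and $\delta$ its adjoint; a subscript on $\delta$ shows the integration variable. For $\phi\in\mathcal P_n$ and $u\in L^2(E;\mathcal P_n)$,

$$\int\|D_x\phi\|^2dx\le n\|\phi\|^2,\qquad\|\delta u\|^2\le(n+1)\int\|u(x)\|^2dx, \tag{1.1}$$

$$D_y\,\delta u=u(y)+\delta_x(D_yu(x)),\qquad \delta(\phi u)=\phi\,\delta u-\int D_x\phi\;u(x)\,dx. \tag{1.2}$$

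The semigroup of $z$ is $P_t=e^{-t\Lambda}$. Here $\Lambda=\delta\rho D$ multiplies a chaos kernel of order $n$ by $\rho_{x_1}+\cdots+\rho_{x_n}$. Consequently, for $c>0$,

$$D_xP_t=e^{-\rho_xt}P_tD_x,\qquad D_x(c+\Lambda)^{-1}=(c+\rho_x+\Lambda)^{-1}D_x. \tag{1.3}$$

For $\phi\in\mathcal P$ in the domain of $\Lambda$, Itô's formula reads

$$d\phi(z_t)=-\Lambda\phi(z_t)\,dt+\int_E\sqrt{2\rho_x}\,D_x\phi(z_t)\,W(dt,dx). \tag{1.4}$$

For a regular model one has

$$dB^{\mathfrak m}_t=-z_t(\rho a\mathsf e)\,dt+\int_E\sqrt{2\rho_x}\,a_x\mathsf e_x\,W(dt,dx). \tag{1.5}$$

We shall join $z_s$ to $z_t$ by a rotation. Let $\tau=t-s>0$, and define $\omega_x\in(0,\pi/2)$ by $\cos\omega_x=e^{-\rho_x\tau}$. Since $\cos\omega\le e^{-\omega^2/2}$ on this interval,

$$\omega_x^2\le C\min(1,\lambda_x\tau). \tag{1.6}$$

By (0.3), $z_t(f)=z_s(f\cos\omega)+\eta(f\sin\omega)$, where $\eta$ is an isonormal process independent of $z_s$. For $0\le u\le1$ put

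$$\xi_u(f)=z_s(f\cos u\omega)+\eta(f\sin u\omega),\qquad\eta_u(f)=-z_s(f\sin u\omega)+\eta(f\cos u\omega).$$

For each $u$ these are independent isonormal processes, and $\xi_0=z_s$, $\xi_1=z_t$. By independence, $\eta_u(v)$ is defined for $\xi_u$-measurable integrands $v$, and $\|\eta_u(v)\|^2=\int\|v(x)\|^2dx$. For $\phi\in\mathcal P$,

$$\phi(\xi_u)-\phi(\xi_0)=\int_0^u\eta_{u'}\big(\omega\,D\phi(\xi_{u'})\big)\,du'. \tag{1.7}$$

For cylindrical polynomials this is the ordinary chain rule. It extends to $\mathcal P$ by (1.1).

DEFINITION 1.1. A group-valued family $(S_{s,t})$ is *reversible* if there are measurable maps $\Phi_\tau$ such that, almost surely and with $\tau=t-s$,

$$S_{s,t}=\Phi_\tau\big((z_{s+u})_{0\le u\le\tau}\big),\qquad S_{s,t}^{-1}=\Phi_\tau\big((z_{t-u})_{0\le u\le\tau}\big).$$

A reversible family with values in a vector space is called *odd*.

The reversed path has the same law as the original one. So reversibility is preserved by limits in probability. It is also preserved by ordered products over uniform partitions of $[s,t]$. Every reversible family satisfies (A).

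REMARK. The process $z$ is determined by $B$ in the following sense. Suppose the increments of $B$ are those of linear functionals of some stationary Gaussian Markov process with covariance $\langle f,e^{-|t-s|A}g\rangle$, where $A$ is positive and self-adjoint. The spectral measure of these functionals must be $c_H^2\lambda^{-2H-1}d\lambda$ times the identity matrix, by uniqueness of the Bernstein representation of $t^{2H}$. By the spectral theorem, that process then splits into a copy of $z$ and an independent part.

**2. A flat connection on the state space.** Fix a model. The path $B^{\mathfrak m}$ is the line integral along $z$ of the constant one-form $a_x\mathsf e_x$. The curvature of this form is $a_xa_y[\mathsf e_x,\mathsf e_y]$. We cancel the curvature degree by degree, using forms of zero divergence.

DEFINITION 2.1. Let $\theta_1(x)=a_x\mathsf e_x$ and $F_1=0$. For $2\le k\le N$ define recursively

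$$F_k(x,y)=\sum_{i+j=k}[\theta_i(x),\theta_j(y)],\qquad U_k(x,y)=(\rho_x+\rho_y+\Lambda)^{-1}F_k(x,y),$$

$$\theta_k(y)=-\delta_x\big(\rho_xU_k(x,y)\big).$$

Put $\theta=\theta_1+\cdots+\theta_N$.

Both $F_k$ and $U_k$ are antisymmetric in $(x,y)$.

LEMMA 2.2. *For $k\le N$, $\theta_k(x)$ is a well defined element of $\mathcal P_{k-1}\otimes\mathfrak g_k$, and*

$$\|\theta_k(x)\|\le C|a_x|\lambda_x^{-(k-1)H}\le C\lambda_x^{-kH}. \tag{2.1}$$

*If $\mathfrak m_n\to\mathfrak m$, then $\theta^n_k(x)\to\theta_k(x)$ in $L^2$ for almost every $x$.*

PROOF. We argue by induction on $k$. The induction hypothesis gives

$$\|F_k(x,y)\|\le C|a_y|\sum_{i+j=k}\lambda_x^{-iH}\lambda_y^{-(j-1)H}.$$

Since $\Lambda\ge0$, (1.1) yields

$$\|\theta_k(y)\|^2\le Ca_y^2\sum_{i+j=k}\lambda_y^{-2(j-1)H}\int_0^\infty\Big(\frac{\lambda}{\lambda+\lambda_y}\Big)^2\lambda^{-2iH}\,\frac{d\lambda}\lambda .$$

The integral equals $C\lambda_y^{-2iH}$, because $0<iH<1$. This proves (2.1).

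If $\mathfrak m_n\to\mathfrak m$, then $F^n_k(x,y)\to F_k(x,y)$ in $L^2$ for almost every $(x,y)$, by induction. The resolvents converge strongly, since they act on kernels by multiplication. The above integrand provides a dominating function in $x$, and the last assertion follows. $\square$

For a compact model, $\theta_k$ and all its chaos kernels vanish as soon as one variable leaves the support of $a$. Thus $\Lambda$ is bounded on all the functionals that appear in the next two lemmas.

LEMMA 2.3. *For a compact model and almost every $(x,y)$,*

$$D_x\theta_k(y)-D_y\theta_k(x)+F_k(x,y)=0\qquad(1\le k\le N). \tag{2.2}$$

*Moreover,*

$$\delta(\rho\theta_k)=0\qquad(2\le k\le N). \tag{2.3}$$

PROOF. Identity (2.2) is trivial for $k=1$. Assume it in degrees below $k$. Summing over the cyclic permutations of $(w,x,y)$, we find

$$\sum_{\rm cyc}D_wF_k(x,y)=\pi_k\sum_{\rm cyc}\big[D_w\theta(x)-D_x\theta(w),\,\theta(y)\big]=-\pi_k\sum_{\rm cyc}\big[[\theta(w),\theta(x)],\theta(y)\big]=0,$$

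by the Jacobi identity. By (1.3),

$$D_wU_k(x,y)=(\rho_w+\rho_x+\rho_y+\Lambda)^{-1}D_wF_k(x,y).$$

This resolvent is symmetric in $(w,x,y)$, so the cyclic sum of $D_wU_k(x,y)$ vanishes too. In other words,

$$D_xU_k(w,y)-D_yU_k(w,x)=D_wU_k(x,y).$$

Using (1.2), we obtain

$$D_x\theta_k(y)-D_y\theta_k(x)=-(\rho_x+\rho_y)U_k(x,y)-\delta_w\big(\rho_wD_wU_k(x,y)\big).$$

The right-hand side is $-(\rho_x+\rho_y+\Lambda)U_k(x,y)=-F_k(x,y)$. This proves (2.2).

For $\phi\in\mathcal P$,

$$\mathbb E[\phi\,\delta(\rho\theta_k)]=-\mathbb E\iint\rho_x\rho_y\,D_xD_y\phi\;U_k(x,y)\,dx\,dy.$$

This is zero, because $D_xD_y\phi$ is symmetric and $U_k$ is antisymmetric. $\square$

LEMMA 2.4. *For a compact model there is a $G^N$-valued functional $\Psi$, with $\pi_k\Psi$ in $\mathcal P_k$ and in the domain of $\Lambda$, such that $D_x\Psi=\Psi\,\theta(x)$.*

PROOF. Suppose $u\in L^2(E;\mathcal P_n)$ satisfies $D_xu(y)=D_yu(x)$. Then the chaos kernels of $u(x)$ are symmetric in all variables, including $x$. Hence $u=Dv$ for a centered $v\in\mathcal P_{n+1}$.

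Assume that we have found $v_j\in\mathcal P_j\otimes\mathfrak g_j$ for $j<k$ with the following property: if $\Psi'=\exp(v_1+\cdots+v_{k-1})$, then the $\mathfrak g$-valued form $\theta'=\Psi'^{-1}D\Psi'$ agrees with $\theta$ in degrees below $k$. Since $D_xD_y\Psi'$ is symmetric,

$$D_x\theta'(y)-D_y\theta'(x)+[\theta'(x),\theta'(y)]=0 .$$

Compare the degree $k$ part of this identity with (2.2). The bracket terms coincide, so $u=\theta_k-\pi_k\theta'$ satisfies $D_xu(y)=D_yu(x)$. Therefore $u=Dv_k$.

Adding $v_k$ to the exponent changes $\pi_k\theta'$ by $Dv_k$ and leaves lower degrees unchanged. After $N$ steps we obtain $\Psi$. All kernels are supported in the support of $a$. $\square$

**3. The first $N$ iterated integrals.** We use the rotation of Section 1.

DEFINITION 3.1. For any model, let $\Theta(u)=\eta_u(\omega\,\theta(\xi_u))$, and set

$$S^{\mathfrak m}_{s,t}=1+\sum_{j=1}^N\int_{0<u_1<\cdots<u_j<1}\Theta(u_1)\cdots\Theta(u_j)\,du_1\cdots du_j\ \in G^N .$$

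Thus $S^{\mathfrak m}_{s,t}$ is the value at $u=1$ of the solution of $g'=g\,\Theta$, $g(0)=1$.

PROPOSITION 3.2. *The family $S^{\mathfrak m}$ is multiplicative and reversible, and $\pi_1S^{\mathfrak m}=B^{\mathfrak m}$. The component $\pi_kS^{\mathfrak m}_{s,t}$ lies in the chaoses of $W$ of order at most $k$, and*

$$\|\pi_kS^{\mathfrak m}_{s,t}\|\le C|t-s|^{kH}\qquad(k\le N,\ s<t). \tag{3.1}$$

*If $\mathfrak m_n\to\mathfrak m$, then $S^{\mathfrak m_n}_{s,t}\to S^{\mathfrak m}_{s,t}$ in $L^2$. For a compact model,*

$$S^{\mathfrak m}_{s,t}=\Psi(z_s)^{-1}\Psi(z_t). \tag{3.2}$$

PROOF. The variable $\pi_k\Theta(u)$ has chaos order at most $k$. By (1.6) and (2.1),

$$\|\pi_k\Theta(u)\|^2\le C\int_0^\infty\min(1,\lambda\tau)\,\lambda^{-2kH}\,\frac{d\lambda}\lambda=C\tau^{2kH}.$$

The integral converges at zero precisely because $kH<\frac12$. The product estimate on chaoses now gives (3.1).

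Let $\mathfrak m_n\to\mathfrak m$. By Lemma 2.2 and dominated convergence, $\omega^n\theta^n\to\omega\theta$ in $L^2(E;\mathcal P_{N-1})$. The pair $(\xi^n_u,\eta^n_u)$ is obtained by composing $W$ with a linear isometry

$$T_n:L^2(E)\oplus L^2(E)\to L^2(\mathbb R\times E).$$

By (0.3) and dominated convergence in $x$, the maps $T_n$ converge strongly to the isometry attached to $\mathfrak m$. So do their tensor powers. Hence $\Theta^n(u)\to\Theta(u)$ in $L^2$, with a bound uniform in $u$ and $n$. This gives the convergence of $S^{\mathfrak m_n}_{s,t}$.

For a compact model, (1.7) and Lemma 2.4 show that $\frac d{du}\Psi(\xi_u)=\Psi(\xi_u)\Theta(u)$. This proves (3.2). Multiplicativity, reversibility and the value of the first level follow from (3.2). They extend to any model by truncation. $\square$

DEFINITION 3.3. For a regular model and $2\le k\le N$, let

$$M_k(t)=\int_0^t\!\int_E\sqrt{2\rho_x}\;\theta_k(x)(z_r)\,W(dr,dx).$$

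By (2.1), $\int\rho_x\|\theta_k(x)\|^2dx$ is finite. Indeed, up to a constant the integrand is at most $\lambda^{1-2kH}$ for $\lambda\le1$, and at most $\lambda^2a^2$ for $\lambda\ge1$. So $M_k$ is a continuous square integrable martingale with stationary increments.

Put $X=B^{\mathfrak m}+M_2+\cdots+M_N$. The drift and the bracket density of $X$ are stationary and have moments of all orders. Hence a $j$-fold iterated Stratonovich integral of $X$ over an interval of length $\tau\le1$ is $O(\tau^{j/2})$ in every $L^p$. The implied constant depends on the model.

PROPOSITION 3.4. *For a regular model, $S^{\mathfrak m}$ is the solution of* (0.4) *in $G^N$.*

PROOF. Suppose first that the model is compact. By (1.2) and (2.3),

$$\Lambda\Psi=\delta(\rho\Psi\theta)=\Psi\Big(\delta(\rho\theta_1)-\int\rho_x\,\theta(x)^2dx\Big).$$

Evaluated at $z_t$, the term $\delta(\rho\theta_1)$ equals $z_t(\rho a\mathsf e)$. So (1.4) and (1.5) give

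$$d\Psi(z_t)=\Psi(z_t)\Big(dX_t+\int\rho_x\,\theta(x)^2(z_t)\,dx\,dt\Big)=\Psi(z_t)\circ dX_t .$$

The claim follows from (3.2).

For a general regular model, consider its truncations. Their drifts and martingale integrands converge in $L^2$, by Lemma 2.2 and dominated convergence, and hence in every $L^p$. By the Burkholder–Davis–Gundy inequality their iterated Stratonovich integrals converge as well. Proposition 3.2 identifies the limit. $\square$

REMARK. The first counterterm is explicit:

$$M_2(t)=-\int_0^t\!\int_E\sqrt{2\rho_y}\,a_y\Big[z_r\Big(\frac{\rho\,a\,\mathsf e}{\rho+\rho_y}\Big),\mathsf e_y\Big]\,W(dr,dy).$$

Let $d\ge2$, $H<\frac14$, $\rho=\lambda$ and $a=c_H\lambda^{-H}e^{-\varepsilon\lambda}$. By scaling, the variance of $M_2(t)$ is a positive constant times $t\varepsilon^{4H-1}$. This is the order of the divergent term found in [20].

**4. Existence of the rough path limit for every $H$.** Lyons' extension theorem determines the iterated integrals of degree $k$ from the lower ones when $kH>1$. For reversible families the condition $kH>\frac12$ turns out to be enough.

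4.1. *Extension of reversible families.* In this subsection the generators of $\mathfrak g$ may have arbitrary positive integer degrees. This will be used in Section 4.4.

LEMMA 4.1. *If $(\Delta_{s,t})$ is odd and square integrable, then*

$$\Big\|\sum_{i=0}^{n-1}\Delta_{ih,(i+1)h}\Big\|\le2\sqrt n\,\|\Delta_{0,h}\| .$$

PROOF. Write $\Delta_i=\Delta_{ih,(i+1)h}$ and $\mathbb E[\Delta_i\mid z_{ih}]=b(z_{ih})$. By reversibility, $\mathbb E[\Delta_i\mid z_{(i+1)h}]=-b(z_{(i+1)h})$. We have

$$2\sum_i\Delta_i=\sum_i\big(\Delta_i-b(z_{ih})\big)+\sum_i\big(\Delta_i+b(z_{(i+1)h})\big)+b(z_0)-b(z_{nh}).$$

By the Markov property, the first sum consists of forward martingale differences, and the second of backward martingale differences. Each sum has norm at most $\sqrt n\,\|\Delta_0\|$. Finally $\|b\|\le\|\Delta_0\|$. $\square$

Fix $T\in(0,\infty]$, and consider intervals of length at most $T$. Call a family in $G^k$ *admissible* if it is multiplicative and reversible and if, for $j\le k$, its component of degree $j$ has chaos order at most $j$ and norm at most $C|t-s|^{jH}$. An admissible family is continuous in $(s,t)$ in every $L^p$.

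PROPOSITION 4.2. *Let $kH>\frac12$, and let $S$ be admissible in $G^{k-1}$.*

1. *$S$ has an admissible extension $S'$ to $G^k$, with constants controlled by those of $S$.*
2. *$S'$ is the only multiplicative reversible extension such that $\|\pi_k\log S'_{0,\tau}\|=o(\sqrt\tau)$ as $\tau\to0$.*
3. *Suppose that families $S^n$, possibly attached to different models, are admissible with uniform constants and converge to $S$ in $L^2$ for each $(s,t)$. Then their extensions converge to $S'$ in the same sense.*

PROOF. Regard $\log S_{s,t}$ as an element of $\mathfrak g_1\oplus\cdots\oplus\mathfrak g_k$ with zero top component, and let $R_{s,t}\in G^k$ be its exponential. Let $R^{(n)}_{s,t}$ be the ordered product of $R$ over the uniform partition of $[s,t]$ into $n$ intervals. This product projects onto $S_{s,t}$. Therefore

$$R^{(n)}_{s,t}=R_{s,t}\exp\Delta^{(n)}_{s,t},\qquad\Delta^{(n)}_{s,t}=\pi_k\log R^{(n)}_{s,t}\in\mathfrak g_k .$$

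The family $\Delta^{(n)}$ is odd and has chaos order at most $k$. With $\tau=t-s$, its norm is at most $C_n\tau^{kH}$.

Let $(t_i)$ be the uniform partition of $[s,t]$ into $l$ intervals. Since $\mathfrak g_k$ is central,

$$\Delta^{(nl)}_{s,t}-\Delta^{(l)}_{s,t}=\sum_{i<l}\Delta^{(n)}_{t_i,t_{i+1}}.$$

Lemma 4.1 gives

$$\big\|\Delta^{(nl)}_{s,t}-\Delta^{(l)}_{s,t}\big\|\le2C_n\,\tau^{kH}\,l^{1/2-kH}. \tag{4.1}$$

Take $n=2$ and $l=2^j$, and sum over $j$. We find that $R^{(2^j)}_{s,t}$ converges to a limit $S'_{s,t}$, locally uniformly in $(s,t)$. The limit is reversible and continuous in $L^2$, and it obeys the required bound. The uniformity of (4.1) also proves part 3.

Now take any $n$, with $l=2^j$. By (4.1), $R^{(n2^j)}_{s,t}$ also converges to $S'_{s,t}$. On the other hand, it converges to the ordered product of $S'$ over the uniform partition into $n$ intervals. Hence $S'_{s,t}=S'_{s,u}S'_{u,t}$ whenever $(u-s)/(t-s)$ is rational. By continuity this holds for every $u$. This proves part 1.

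Two extensions as in part 2 differ in degree $k$ by an odd additive family $\Delta$ with $\|\Delta_{0,\tau}\|=o(\sqrt\tau)$. By Lemma 4.1,

$$\|\Delta_{0,\tau}\|\le2\sqrt n\,\|\Delta_{0,\tau/n}\|\longrightarrow0 .$$

So $\Delta=0$. $\square$

Starting from $S^{\mathfrak m}$ and applying Proposition 4.2 repeatedly with $T=\infty$, we obtain an admissible family $\mathbf B^{\mathfrak m}$ of any order $J$. It satisfies (A) and (B) uniformly in the model, and it depends continuously on the model. We define $\mathbf B$ to be $\mathbf B^{\mathfrak m}$ for the exact model.

PROPOSITION 4.3. *For a regular model and every $J$, $\mathbf B^{\mathfrak m}$ is the solution of* (0.4) *in $G^J$.*

PROOF. Let $\widetilde S$ be that solution. It is multiplicative, and by Proposition 3.4 it extends $S^{\mathfrak m}$. For $k>N$, every term of $\pi_k\log\widetilde S_{0,\tau}$ involves at least two integrations against $X$. So this component is $O(\tau)$ in $L^2$. By part 2 of Proposition 4.2, it remains only to check that $\widetilde S$ is reversible.

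Expanding the logarithm in Proposition 3.4, and writing $\tau=t-s$, we get

$$\log S^{\mathfrak m}_{s,t}=X_{s,t}+\tfrac12\int_s^t[X_{s,u},dX_u]+O_{L^2}(\tau^{3/2}),$$

where the bracket is truncated at degree $N$. The Itô correction vanishes by antisymmetry. So the middle term is a martingale increment of norm $O(\tau)$, plus a term $O_{L^2}(\tau^{3/2})$.

It follows that $X_{s,t}$ is the $L^2$ limit of $\sum_i\log S^{\mathfrak m}_{t_i,t_{i+1}}$ along uniform partitions. Hence $(X_{s,t})$ is odd. By the Wong–Zakai theorem for continuous semimartingales ([7], Chapter 14), $\widetilde S_{s,t}$ is the limit in probability of $\prod_i\exp X_{t_i,t_{i+1}}$. So $\widetilde S$ is reversible. $\square$

4.2. *Absence of drift.*

PROPOSITION 4.4. *For every model, $\mathbf B^{\mathfrak m}$ satisfies* (C).

PROOF. Take $s=0$, $r=-u<0$ and $h\le1$. Let $\ell$ be a coordinate of $\pi_k\log\mathbf B^{\mathfrak m}_{0,h}$, with $k\ge2$. By the Markov property, $\mathbb E[\ell\mid\mathcal F_{-u}]=f(z_{-u})$ for some $f\in\mathcal P_k$. Put $g=P_uf$. Since $z$ is reversible and $\ell$ is odd,

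$$\|f\|^2=\mathbb E[f(z_{-u})\,\ell]=\mathbb E[g(z_0)\,\ell]=-\tfrac12\,\mathbb E\big[(g(z_h)-g(z_0))\,\ell\big]. \tag{4.2}$$

The spectral theorem gives

$$\|g(z_h)-g(z_0)\|\le(h/u)^{1/2}\|f\|,\qquad\|\Lambda g\|\le\|f\|/u .$$

If $k>N$, we conclude that $\|f\|\le Cu^{-1/2}h^{1/2+kH}=o(h)$.

Now let $2\le k\le N$. We prove that $\|f\|\le C_uh^{1+H}$, uniformly over models. By truncation we may assume that the model is compact. Then $\ell$ is a coordinate of $\pi_k\log(\Psi(z_0)^{-1}\Psi(z_h))$.

Use Lemma 2.4 and the formula for the differential of the logarithm. They show that for $0<v<h$, the Malliavin derivative of $\ell$ with respect to $W$ at $(v,x)$ is the corresponding coordinate of

$$\sqrt{2\rho_x}\,e^{-\rho_x(h-v)}\big(\theta_k(x)(z_h)+Q(x)\big).$$

Here $Q(x)$ is a linear combination of the terms $\pi_k(\operatorname{ad}\log S^{\mathfrak m}_{0,h})^j\,\theta(x)(z_h)$ with $j\ge1$. By (2.1) and (3.1),

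$$\|Q(x)\|\le Ch^H\sum_{j<k}\lambda_x^{-jH}.$$

We insert (1.4) into (4.2) and use the duality between the Itô integral and the Malliavin derivative:

$$\begin{aligned}\mathbb E\big[(g(z_h)-g(z_0))\ell\big]={}&-\int_0^h\mathbb E[\Lambda g(z_v)\,\ell]\,dv\\&+2\int_0^h\!\!\int_E\rho_xe^{-\rho_x(h-v)}\,\mathbb E\big[D_xg(z_v)\,\big(\theta_k(x)(z_h)+Q(x)\big)\big]\,dx\,dv .\end{aligned}$$

The first integral is at most $Ch^{1+kH}\|f\|/u$.

By (1.3) and (2.3), the contribution of $\theta_k$ is

$$2\int_0^h\mathbb E\int_E\rho_x\,D_x(P_{h-v}g)\,\theta_k(x)\,dx\,dv=2\int_0^h\mathbb E\big[P_{h-v}g\;\delta(\rho\theta_k)\big]\,dv=0 .$$

Finally, $\|D_xg\|\le e^{-\rho_xu}\|D_xf\|$. By the Cauchy–Schwarz inequality and (1.1), the contribution of $Q$ is at most

$$Ch^{1+H}\|f\|\sum_{j<k}\Big(\int_0^\infty\lambda^{2-2jH}e^{-2u\lambda/C_0}\,\frac{d\lambda}\lambda\Big)^{1/2}=C_uh^{1+H}\|f\| .$$

Dividing (4.2) by $\|f\|$ finishes the proof. $\square$

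4.3. *Uniqueness and convergence.*

PROOF OF THEOREM 0.1. Existence and part 1 have been established.

Let $\mathbf B'$ be another lift satisfying (A), (B) and (C), and suppose that it agrees with $\mathbf B$ in degrees below $k$, where $k\ge2$. Then

$$\Delta=\pi_k(\mathbf B'-\mathbf B)=\pi_k(\log\mathbf B'-\log\mathbf B)$$

is additive, adapted, stationary and continuous in $L^2$.

Fix $r$ and $\zeta\in L^2(\mathcal F_r)$. The function $s\mapsto\mathbb E[\zeta\,\Delta_{r,s}]$ is continuous on $[r,\infty)$. By (C), its right derivative vanishes on $(r,\infty)$. Hence it is identically zero.

So $\Delta$ is the increment family of a martingale with stationary increments, and $\|\Delta_{0,t}\|^2=ct$ for some $c\ge0$. By (B), $ct\le Ct^{2kH}$ for all $t>0$. Since $2kH\ne1$, we get $c=0$. Uniqueness follows by induction on $k$.

For part 2, the change of variables $(t,\lambda)\mapsto(ct,\lambda/c)$ turns $W$, after normalization, into another white noise. The path of the exact model for that noise is $c^{-H}B_{c\,\cdot}$. The rescaled lift satisfies (A), (B) and (C) for the new noise, so uniqueness gives self-similarity.

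For part 3, let $H>\frac14$, so that $N=1$ and $S^{\mathfrak m}_{s,t}=\exp B_{s,t}$. The Coutin–Qian lift is the limit in every $L^p$ of the iterated integrals of piecewise linear interpolations, along any partitions whose mesh tends to zero ([7], Chapter 15). Using uniform partitions of $[s,t]$, we see that it is reversible. It satisfies (B) by scaling. By part 2 of Proposition 4.2 it equals $\mathbf B$. $\square$

PROOF OF THEOREM 0.2. The martingales of Definition 3.3 have the property in part 1, by Proposition 3.4 and (3.1).

Let $(M'_j)$ be another such family, with $M'_j=M_j$ for $j<k$. Then the two solutions of (0.4) differ in degree $k$ by the increments of $M'_k-M_k$. This martingale has variance $ct$, which must be $o(t)$. So $M'_k=M_k$.

For part 2, the solutions of (0.4) are the families $\mathbf B^{\mathfrak m_n}$, by Proposition 4.3. They satisfy (B) uniformly, and they converge to $\mathbf B$ in $L^2$ for each $(s,t)$. By Kolmogorov's criterion and interpolation ([7], Appendix A), these two facts imply that the continuous versions converge in $\gamma$-Hölder distance, in every $L^p$, for every $\gamma<H$.

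For part 3, fix $\gamma<H$ and $J=\lfloor1/\gamma\rfloor$. Note that $J\ge2N$. We first check that $Y^n$ solves (0.2) with the lift $\mathbf B^{\mathfrak m_n}$.

Write the driver $X^n$ of (0.5) in a homogeneous basis $(v_\alpha)$ of $\mathfrak g_1\oplus\cdots\oplus\mathfrak g_N$. Its Stratonovich lift is almost surely $\beta$-Hölder for every $\beta<\frac12$; we fix $\beta>\frac13$. The pathwise Taylor expansion of (0.5) ([7], Chapters 10 and 17) is

$$Y^n_t=Y^n_s+\sum_{j=1}^J\sum_{\alpha_1,\ldots,\alpha_j}(V_{v_{\alpha_1}}\cdots V_{v_{\alpha_j}}\mathrm{Id})(Y^n_s)\int_{s<u_1<\cdots<u_j<t}\circ\,dX^{n,\alpha_1}_{u_1}\cdots\circ dX^{n,\alpha_j}_{u_j}+O(|t-s|^{(J+1)\beta}).$$

By Proposition 4.3, the terms in which $v_{\alpha_1}\cdots v_{\alpha_j}$ has total degree at most $J$ add up to the sum in (0.2). Each of the other terms has total degree greater than $2N$, and so has $j\ge3$. These terms are $O(|t-s|^{3\beta})=o(|t-s|)$.

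Thus $Y^n$ solves (0.2). Part 2 and the continuity of the solution map give $Y^n\to Y$.

Finally, $Y_t$ is a measurable function of $Y_s$ and $(z_u)_{s\le u\le t}$, and this function depends only on $t-s$. Since $z$ is a time-homogeneous Markov process, so is $(z,Y)$. $\square$

4.4. *The exponents $H=\frac14,\frac16,\ldots$.*

PROOF OF THEOREM 0.3. Let $H=1/(2N)$, and choose $H'<H$ with $(N+1)H'>\frac12$. Given a model of exponent $H$, write $a=a^++a^-$, where $a^+=a\mathbf 1_{[1,\infty)}$.

The pair $(a^+,\rho)$ is a model of exponent $H'$, and $NH'<\frac12$. Sections 2 and 3 attach to it a family $S^+$ in $G^N$ and, if it is regular, martingales $M_k$ and a driver $X^+$. None of these depends on $H'$.

The model $(a^-,\rho)$ is always regular. Its path $B^-$ has odd increments, with $\|B^-_{s,t}\|\le C|t-s|^{1/2}$.

Add to $\mathfrak g$ new generators $\mathsf e'_1,\ldots,\mathsf e'_d$ of degree $N$. They are central modulo terms of degree greater than $N$. Therefore

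$$S^+_{s,t}\exp\Big(\sum_iB^{-,i}_{s,t}\,\mathsf e'_i\Big)$$

is admissible with exponent $H'$ for every finite $T$. Extend it to degree $NJ$ by Proposition 4.2. By part 2 of that proposition, the extension depends neither on $H'$ nor on $T$. It is continuous in the model. For a regular model, the proof of Proposition 4.3 shows that it solves (0.4) with driver $X^++\sum_iB^{-,i}\mathsf e'_i$.

Let $\mathbf B^{\mathfrak m}$ be the image of this extension in $G^J$ under the morphism that fixes $\mathsf e_i$ and sends $\mathsf e'_i$ to $\mathsf e_i$. It is multiplicative and reversible, with first level $B^{\mathfrak m}$. For a regular model it solves (0.4) with $X=B^{\mathfrak m}+\sum_kM_k$. A word of length $k$ has degree at least $k$. So (B) holds with exponent $H'$ on intervals of bounded length, uniformly in the model.

For $k\ge2$, the component $\pi_k\log\mathbf B^{\mathfrak m}$ is a sum of two kinds of terms. One is $\pi_k\log S^+$, present only if $k\le N$. The others are images of components of degree greater than $N$. The two cases in the proof of Proposition 4.4 apply to them respectively, and give (C).

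The proofs of parts 2 and 3 of Theorem 0.2 now apply without change. $\square$

**5. Non-existence in the filtration of FBM.** We use the Mandelbrot–Van Ness representation

$$B_{s,t}=\int\big(K(t-w)-K(s-w)\big)\,d\beta_w,\qquad K(y)=c\,y_+^{H-1/2},\quad c>0 .$$

Here $\beta$ is a two-sided Brownian motion whose increments before time $t$ generate $\mathcal G_t$; see [17] and the appendix of [23].

PROOF OF THEOREM 0.4. Suppose that such a lift exists. Let $A$ and $A'$ be the coefficients of $\mathsf e_1\mathsf e_2$ and $\mathsf e_1\mathsf e_2\mathsf e_2$ in $\log\mathbf B$. The Baker–Campbell–Hausdorff formula gives

$$A_{s,t}-A_{s,u}-A_{u,t}=\tfrac12\big(B^1_{s,u}B^2_{u,t}-B^2_{s,u}B^1_{u,t}\big), \tag{5.1}$$

$$A'_{s,t}-A'_{s,u}-A'_{u,t}=\tfrac12\big(A_{s,u}B^2_{u,t}-B^2_{s,u}A_{u,t}\big)+Q. \tag{5.2}$$

Here $Q$ is a linear combination of products of one increment of $B^1$ and two increments of $B^2$, taken over $[s,u]$ or $[u,t]$.

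*Step 1: consequences of* (C) *in degree 2.* Fix $r$, and let $f\in L^2(\mathbb R)$ have compact support in $(-\infty,r)$. Put

$$Z=\int f\,d\beta^1,\qquad\varphi(t)=\int f(w)K(t-w)\,dw .$$

The function $\varphi$ is smooth on $[r,\infty)$, and $\mathbb E[ZB^1_{s,t}]=\varphi(t)-\varphi(s)$.

For $r\le s\le t$, let $I_{s,t}$ be the orthogonal projection of $ZA_{s,t}$ onto the first chaos of $\beta^2$. It is $\mathcal G_t$-measurable. Define also

$$I^0_{s,t}=\tfrac12\big(\varphi(t)-\varphi(s)\big)B^2_{s,t}-\int_s^tB^2_{s,v}\,\varphi'(v)\,dv .$$

On compact intervals, $\|I^0_{s,t}\|=O(|t-s|^{1+H})$. By (5.1), $I-I^0$ is additive.

Let $r\le s'<s$, and let $\zeta$ be a $\mathcal G_{s'}$-measurable element of the first chaos of $\beta^2$. By (C),

$$\mathbb E[\zeta\,(I-I^0)_{s,s+h}]=o(h).$$

As in the proof of Theorem 0.1, it follows that $(I-I^0)_{s',s}$ is orthogonal to every such $\zeta$. Hence there is $q\in L^2_{\rm loc}[r,\infty)$ such that

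$$I_{s,t}=I^0_{s,t}+\int_s^tq\,d\beta^2 .$$

*Step 2: condition* (C) *in degree 3 forces $q=0$.* Take $s>r$, $u=s+h$ and $t=s+2h$. Multiply (5.2) by $Z$ and take expectations.

The left-hand side is $o(h)$ by (C). For the term $A'_{u,t}$ we also use stationarity, which gives

$$\|\mathbb E[A'_{u,t}\mid\mathcal G_r]\|=\|\mathbb E[A'_{s,u}\mid\mathcal G_{r-h}]\|\le\|\mathbb E[A'_{s,u}\mid\mathcal G_r]\| .$$

On the right-hand side, $\mathbb E[ZQ]$ and the contributions of $I^0$ are $O(h^{1+2H})$. Moreover $\int_u^tq\,d\beta^2$ is independent of $B^2_{s,u}$. We are left with

$$\int_s^uq(w)\big(K(t-w)-K(u-w)\big)\,dw=o(h).$$

For almost every $s$ we have $\int_s^{s+h}|q-q(s)|^2=o(h)$. At such a point, by the Cauchy–Schwarz inequality, the last integral equals

$$q(s)\,c\,\frac{2^{H+1/2}-2}{H+1/2}\,h^{H+1/2}+o(h^{H+1/2}).$$

Since $H<\frac12$, we obtain $q(s)=0$. Thus $I=I^0$.

*Step 3: the area is not square integrable.* Since $A_{0,1}\in L^2$, there is $\psi\in L^2(\mathbb R^2)$ such that

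$$\mathbb E\Big[A_{0,1}\int f\,d\beta^1\int g\,d\beta^2\Big]=\iint\psi(w_1,w_2)f(w_1)g(w_2)\,dw_1dw_2 .$$

Let $0<r<1$. Take $f$ and $g$ with compact supports in $(0,r)$ and $(r,1)$ respectively, and put $\chi(v)=\int g(w)K(v-w)\,dw$.

Split $A_{0,1}$ at time $r$ by (5.1). The terms $A_{0,r}$ and $B^2_{0,r}B^1_{r,1}$ do not contribute. By Step 2, the expectation equals

$$\tfrac12\varphi(1)\chi(1)-\int_r^1\chi(v)\varphi'(v)\,dv .$$

Since $K'<0$ on $(0,\infty)$, it follows that for almost all $0<w_1<w_2<1$,

$$\psi(w_1,w_2)=\tfrac12K(1-w_1)K(1-w_2)+\int_{w_2}^1K(v-w_2)\,|K'(v-w_1)|\,dv .$$

For $w_2\le\frac12$, restrict the integral to $v\le2w_2-w_1$. This gives

$$\psi(w_1,w_2)\ge c'(w_2-w_1)^{2H-1}$$

with $c'>0$. The right-hand side is not square integrable when $H\le\frac14$. This contradiction proves the theorem. $\square$
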